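\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Cov}{Cov}

\title{The scaling limit of the classical dipole gas\\ at arbitrary activity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the classical dipole gas on $\Z^d$, $d\ge2$, without a smallness assumption. For every temperature and every activity $z\ge0$, we show that the generating function of the infinite volume gas converges in the scaling limit to that of a Gaussian free field with a renormalized dielectric constant. We also find the scaling limit on a torus when the dipoles occupy a container, which may leave out an arbitrarily small fraction of the volume. The dielectric constant does not depend on the shape of the container. For the completely filled torus we obtain partial results. The method is based on correlation inequalities and reflections, and involves no expansion.
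\end{abstract}

\section{Introduction}

The purpose of this paper is to remove the condition of small activity from the scaling limit of the lattice dipole gas. In the sine-Gordon representation, the gas with activity $z$ and inverse temperature $\beta$ is the gradient field with potential
\begin{equation}\label{eq:U}
U(t)=\tfrac12t^2-2z\cos(\sqrt\beta\,t)\;.
\end{equation}
Its thermodynamic limit was constructed for all $z\ge0$ by Fr\"ohlich and Park \cite{FP78}, and the absence of screening was studied by Fr\"ohlich and Spencer \cite{FS81}. One expects that at large distances the only effect of the dipoles is to divide the Coulomb potential by a constant $\epsilon$. For small $|z|$ this is understood through the renormalization group \cite{GK83,BY90,Dim09}. In particular Shen \cite{She13} proved, by a method based on harmonic extensions, that on tori of side $L^N$ the generating function has a Gaussian limit when $|z|$ and the test function are small.

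Other results come from the theory of gradient fields. The homogenization method of Naddaf and Spencer \cite{NS97} applies when $U$ is uniformly convex, that is, when $2|z|\beta<1$. Non-convex potentials have been treated in perturbative regimes \cite{CD12,Hil16,AK23} and for mixtures of Gaussians \cite{BS11}. The widest non-perturbative result we know is that of Buchholz, Cotar and Schweiger \cite{BCS26}. They obtain a Gaussian limit for every tempered ergodic infinite volume state of zero tilt, provided that $U''$ is bounded and $U'(t)\ge\alpha t$ on $[0,\infty)$ for some $\alpha>0$. For \eqref{eq:U} with $z\ge0$ this means $2z\beta<4.603\dots$, which is the range in which $U$ has a single critical point. Beyond it $U$ has several wells, and their number is unbounded as $z\beta\to\infty$.

We prove the Gaussian scaling limit for \emph{all} $z\ge0$, $\beta>0$ and $d\ge2$, and for test functions of any size. We do so for the infinite volume state of \cite{FP78} (Theorem~\ref{thm:infinite}), for free boundary conditions (Proposition~\ref{prop:free}), and on a torus with the dipoles in a container (Theorem~\ref{thm:container}). The container has to leave a corridor of arbitrarily small relative width. When the torus is completely filled, as in \cite{She13}, our result is weaker: we prove the Gaussian upper bound, the macroscopic linear response, and the limit on a range of mesoscopic scales for almost every $\beta$ (Theorem~\ref{thm:filled}). We do not prove the matching lower bound at the scale of the filled torus, and we say nothing about $z<0$.

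In method, the closest works are two manuscripts of OpenAI \cite{OAI26a,OAI26b} on two-dimensional integer valued heights. They define the effective coefficient by free squares, obtain an upper bound by cutting, and call a test function saturated if it attains this bound. They then produce saturated functions by folding, with seeds of the form $F(x_1)-F(x_2)$ for the diagonal folds. We use these ideas, and Section~\ref{sec:upper} is a version of their cutting argument. Subadditive quantities of this type are also familiar from stochastic homogenization \cite{AKM19}.

The heights in \cite{OAI26a,OAI26b} are attractive (they satisfy the FKG lattice condition), which fails for \eqref{eq:U} as soon as $U$ is not convex. We use reflection positivity instead. Our main step is an exact inequality which compares an odd periodic test function in a very large free domain with a single cell of that function in infinite volume. Combined with an induction on the number of variables, it reaches the infinite volume state in every dimension without any mixing estimate.

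\section{Outline of the paper}

\subsection{Settings and notations}

Let $d\ge2$ and let $\ee_1,\dots,\ee_d$ be the unit vectors. The edge $e=(x,i)$ joins $x\in\Z^d$ to $x+\ee_i$, and $E$ is the set of all edges. A \emph{field} is a real function on edges, understood to change sign when an edge is reversed. The gradient of a function is the field $\partial\phi(x,i)=\phi(x+\ee_i)-\phi(x)$, and $\partial^*$ is the adjoint of $\partial$. A field $h$ is divergence free if $\partial^*h=0$. For $D\subset E$ we write $(g,h)_D=\sum_{e\in D}g(e)h(e)$ and $\|h\|_D^2=(h,h)_D$, and we drop $D$ when it is clear. A vector $p\in\R^d$ is identified with the constant field $(x,i)\mapsto p_i$.

For $A\subset\Z^d$ and $\Omega\subset\R^d$ let
\[
E(A)=\{(x,i):x\in A\}\;,\qquad E_n(\Omega)=E(n\Omega\cap\Z^d)\;,\qquad K_n=E_n([0,1)^d)\;.
\]
A box is a product of finite integer intervals. Let $\T=\R^d/\Z^d$ and $\T_n=(\Z/n\Z)^d$. The edges of $\T_n$ are identified with $K_n$.

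We write $h_n\leadsto h$ if the step functions $y\mapsto n^{d/2}\big(h_n(\lfloor ny\rfloor,i)\big)_{i\le d}$ converge to the vector field $h$ in $L^2$. This implies $\|h_n\|\to\|h\|_{L^2}$ and $\|h_n\|_\infty\to0$.

\subsection{The model and its generating functions}

Throughout, $\beta>0$ and $z\ge0$. Let $\E$ be the expectation for the gradient $\eta=\partial\phi$ of the massless Gaussian free field on $\Z^d$ or $\T_n$. Its covariance is $\partial(-\Delta)^{-1}\partial^*$. The gas with dipoles on a finite set of edges $\Lambda$ is
\[
\langle\,\cdot\,\rangle_\Lambda=\frac{\E[\,\cdot\;e^{zW(\Lambda,\eta)}]}{\E[e^{zW(\Lambda,\eta)}]}\;,\qquad
W(\Lambda,\eta)=2\sum_{e\in\Lambda}\cos\big(\sqrt\beta\,\eta(e)\big)\;.
\]
The factor $2$ counts the two orientations, and the normalization is that of \cite{She13}. On $\Z^d$ the limit $\langle\,\cdot\,\rangle$ as $\Lambda\uparrow E$ exists \cite{FP78}; see Proposition~\ref{prop:thermo}.

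Let $f$ be a function of integral zero in $C_c^\infty(\R^d)$ or $C^\infty(\T)$, and put
\[
\phi(f_n)=\sum_xf_n(x)\phi(x)\;,\qquad f_n(x)=n^{(d-2)/2}\int_{(x+[0,1)^d)/n}f\;.
\]
Thus $f_n(x)\approx n^{-(d+2)/2}f(x/n)$. Averaging over cells makes $\sum_xf_n(x)=0$, so that $\phi(f_n)$ is a function of $\eta$. We consider three generating functions:
\[
Z^\infty_n(f)=\langle e^{\phi(f_n)}\rangle\ \text{ on }\Z^d\;,\qquad
Z^\Omega_n(f)=\langle e^{\phi(f_n)}\rangle_{E_n(\Omega)}\;,\quad
Z_n(f)=\langle e^{\phi(f_n)}\rangle_{K_n}\ \text{ on }\T_n\;.
\]

\subsection{Some preparative steps}

For a smooth vector field $h$, let $[h]_n(x,i)$ be $n^{(d-2)/2}$ times the integral of $h_i$ over the common face of the cells $(x+[0,1]^d)/n$ and $(x+\ee_i+[0,1]^d)/n$. Then $[h]_n\leadsto h$, and the divergence theorem gives $\partial^*[h]_n=(-\dv h)_n$. Every $f$ as above equals $-\dv h$ for a smooth $h$, compactly supported or periodic respectively. For any such $h$,
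\begin{equation}\label{eq:flux}
\phi(f_n)=([h]_n,\eta)\;.
\end{equation}

For a finite $D\subset E$, let $\G_D\subset\R^D$ be the space of restrictions of gradients to $D$. The \emph{free measure} $\nu_D$ is the probability measure on $\G_D$ with density proportional to $\exp(-\sum_{e\in D}U(\eta(e)))$. It is even. We set
\[
F_D(h)=\log\int e^{(h,\eta)_D}\,d\nu_D\;,\qquad V_D(h)=\int(h,\eta)_D^2\,d\nu_D\;.
\]
The dielectric constant is defined by
\begin{equation}\label{eq:eps}
\epsilon=\epsilon(d,z,\beta)=\frac1v\;,\qquad v=\inf_{\ell\ge1}v_\ell\;,\qquad v_\ell=\ell^{-d}\,V_{K_\ell}(\ee_1)\;.
\end{equation}
We will see that $1\le\epsilon\le1+2z\beta$, that $\epsilon$ is nondecreasing in $z$, and that $\epsilon>1$ for $z>0$.

\subsection{Outline of main ideas}

\subsubsection*{1) Cutting.}
The correlation inequalities of Section~\ref{sec:ineq} show that $V_D\le2F_D$, and that both quantities increase when $D$ is cut into independent pieces. Cutting into cubes of a large fixed size gives $2F_D(h)\lesssim v\|h\|^2$ for small, slowly varying $h$ (Section~\ref{sec:upper}). So everything is reduced to the reverse inequality for the variance of gradient test fields.

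\subsubsection*{2) Reflections.}
By definition of $v$, the reverse inequality holds for constant fields in free boxes. Even reflection of a test function can only increase the variance per unit volume, and odd reflection can only decrease it. Hence a lower bound passes from one cell to its even periodic extension, and from an odd periodic function to one of its cells. The two operations are linked by the identity
\[
\sin^2\pi s-\sin^2\pi t=\sin\pi(s+t)\,\sin\pi(s-t)\;.
\]
Each term on the left is an even periodic function of one variable, while the right side is odd about all sides of a square cell. This allows us to localize a test function in one more variable at a time (Section~\ref{sec:lower}).

\subsubsection*{3) Gluing.}
A container together with a thin collar is first cut out of the torus. It is glued back by a quadratic form in finitely many macroscopic observables, which are already known to be Gaussian in the limit. The remaining discrepancy is harmonic in the container and has a small relative entropy (Section~\ref{sec:proofs}).

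\subsubsection*{Main results: the scaling limit}

Let $P$ be the orthogonal projection onto gradients in $L^2(\R^d;\R^d)$.

\begin{thm}\label{thm:infinite}
Let $d\ge2$, $\beta>0$ and $z\ge0$. For every $f\in C_c^\infty(\R^d)$ with $\int f=0$,
\begin{equation}\label{eq:main}
\lim_{n\to\infty}Z_n^\infty(f)=\exp\Big(\frac12\int_{\R^d}f\,(-\epsilon\Delta)^{-1}f\Big)\;.
\end{equation}
More generally, $\log\langle e^{(h_n,\eta)}\rangle\to\|Ph\|_{L^2}^2/(2\epsilon)$ whenever $h_n\leadsto h$ and each $h_n$ has finite support.
\end{thm}

\begin{thm}\label{thm:container}
Let $d\ge2$, $\beta>0$ and $z\ge0$. Let $\Omega$ be an open set with $\overline\Omega\subset(0,1)^d$ whose boundary has measure zero, and let $\epsilon_\Omega=1+(\epsilon-1)1_\Omega$. For every $f\in C^\infty(\T)$ with $\int f=0$,
\[
\lim_{n\to\infty}Z_n^\Omega(f)=\exp\Big(\frac12\int_\T f\,(-\dv\epsilon_\Omega\nabla)^{-1}f\Big)\;.
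\]
\end{thm}

Put $Q(f)=\frac12\int_\T f(-\epsilon\Delta)^{-1}f$. With $\Omega=(\delta,1-\delta)^d$, Theorem~\ref{thm:container} gives
\[
\lim_{\delta\to0}\lim_{n\to\infty}Z_n^\Omega(f)=e^{Q(f)}\;,
\]
which is the formula of \cite{She13}, now at every activity. Without a corridor we have the following.

\begin{thm}\label{thm:filled}
Let $d\ge2$ and $z\ge0$. In (a) and (b), $\beta>0$ is arbitrary and $f\in C^\infty(\T)$ has integral zero.
\begin{enumerate}
\item[(a)] $\limsup_nZ_n(f)\le e^{Q(f)}$.
\item[(b)] $\lim_{s\to0}\limsup_n\big|s^{-2}n^{-d}\log Z_n(sn^{d/2}f)-Q(f)\big|=0$.
\item[(c)] Fix an integer $L\ge2$. For Lebesgue almost every $\beta$ the following holds. Let $n=L^N$, and let $m=m_N\to\infty$ be integers with $m\le n^\alpha$ for some $\alpha<1/d$. Then for every $f\in C_c^\infty(\R^d)$ with $\int f=0$, the expectation $\langle e^{\phi(f_m)}\rangle_{K_n}$ on $\T_n$ converges to the right side of \eqref{eq:main}.
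\end{enumerate}
\end{thm}

Applied to linear combinations of test functions, each of the limit theorems also gives joint convergence in law and convergence of all moments.

\section{Correlation inequalities}\label{sec:ineq}

\subsection{Monotonicity}

Let $D$ be a finite set, $\Lambda\subset D$, and $\G$ a linear subspace of $\R^D$. Let $q$ be a quadratic form with $q\ge\|\cdot\|^2$. We denote by $\nu(\G,q,\Lambda)$ the probability measure on $\G$ with density proportional to $\exp(-\frac12q(\eta)+zW(\Lambda,\eta))$. For example $\nu_D=\nu(\G_D,\|\cdot\|^2,D)$. The gas on the torus is $\nu(\G_n^{\rm per},\|\cdot\|^2,\Lambda)$, where $\G_n^{\rm per}\subset\G_{K_n}$ is the space of gradients of functions on $\T_n$.

The following inequalities are not new. The method is Ginibre's \cite{Gin70}, applied to this model in \cite{FP78}, and the lower bound in (ii) is the analogue of an inequality of Regev and Stephens-Davidowitz \cite{RS17}.

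\begin{lem}\label{lem:ginibre}
Let $F(h)$ and $V(h)$ be the logarithmic generating function and the variance of $(h,\eta)$ under $\nu(\G,q,\Lambda)$.
\begin{enumerate}
\item[(i)] $F(h)$ and $V(h)$ do not increase when $q$, $\Lambda$ or $z$ is increased, or when $\G$ is replaced by a subspace.
\item[(ii)] $V(h)\le2F(h)\le\|h\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Write two independent samples as $s+t$ and $s-t$. The density of $(s,t)$ is proportional to
\[
e^{-q(s)-q(t)}\exp\Big(4z\sum_{e\in\Lambda}\cos(\sqrt\beta s(e))\cos(\sqrt\beta t(e))\Big)\;.
\]
Expanding the second exponential shows that $\mathcal B(A,A')$, the expectation of $A(s)A'(t)$, is a symmetric nonnegative bilinear form on functions of at most exponential growth. For linear forms $X=(h,\cdot)$ and $Y$, the addition formulas give
\[
\Cov(\cosh X,\cos Y)=-2\,\mathcal B(\sinh X\sin Y,\sinh X\sin Y)\le0\;,
\]
\[
\Cov(\cosh X,Y^2)=4\,\mathcal B(Y\sinh X,Y\sinh X)\ge0\;.
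\]
Since $e^{F(h)}$ is the expectation of $\cosh X$, differentiation proves monotonicity of $F$ in $q$ and in the activity of each edge. A subspace is reached by adding $\lambda\sum_jY_j^2$ to $q$ and letting $\lambda\to\infty$. Expansion at $h=0$ gives (i) for $V$.

Comparison with $\Lambda=\emptyset$ gives $2F(h)\le\|h\|^2$. Finally, by the Cauchy--Schwarz inequality,
\[
e^{4F(h)}=\mathcal B(e^{2X},1)^2\le\mathcal B(e^{2X},e^{2X})=e^{F(2h)}\;.
\]
Hence $F(h)\ge4^jF(2^{-j}h)$, which tends to $\frac12V(h)$ as $j\to\infty$.
\end{proof}

If $D$ is the disjoint union of $D_1$ and $D_2$, then $\G_D\subset\G_{D_1}\oplus\G_{D_2}$. Therefore
\begin{equation}\label{eq:cut}
F_D(h)\le F_{D_1}(h)+F_{D_2}(h)\;,\qquad V_D(h)\le V_{D_1}(h)+V_{D_2}(h)\;.
\end{equation}
In particular $F_D(h)$ and $V_D(h)$ are nonincreasing in $D$ once $D$ contains the support of $h$. If $D$ is infinite and $h|_D$ has finite support, we define them as the decreasing limits along finite subsets exhausting $D$. Then $V_D$ is still a quadratic form, and \eqref{eq:cut} and Lemma~\ref{lem:ginibre}(ii) remain true.

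\begin{prop}\label{prop:thermo}
On $\Z^d$, for finitely supported $h$, one has $\lim_{\Lambda\uparrow E}\log\langle e^{(h,\eta)}\rangle_\Lambda=F_E(h)$.
\end{prop}

\begin{proof}
Let $\Lambda\subset D$ be finite sets containing the support of $h$, and let $F_{D,\Lambda}$ refer to $\nu(\G_D,\|\cdot\|^2,\Lambda)$. As $D\uparrow E$, the spaces $\G_D\oplus\ell^2(E\setminus D)$ decrease to the space of square summable gradients. The orthogonal projections converge strongly, and the limit is $\partial(-\Delta)^{-1}\partial^*$ by Fourier transform. These projections are the covariances of the underlying Gaussians, so $F_{D,\Lambda}(h)\to\log\langle e^{(h,\eta)}\rangle_\Lambda$. Now $F_{D,\Lambda}(h)$ is nonincreasing in both $D$ and $\Lambda$. The iterated limit is thus the infimum over all pairs, which is $\inf_DF_{D,D}(h)$.
\end{proof}

\subsection{Reflection positivity}

Let $\theta$ be the reflection in a hyperplane $\{x_i=c\}$ or $\{x_i\pm x_j=c\}$, with $c\in\Z$. It acts on fields by pull-back, so that $\theta\,\partial u=\partial(u\circ\theta)$. We use reflection positivity \cite{FILS78} in the following form.

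\begin{lem}\label{lem:RP}
Let $D\subset E$ be invariant under $\theta$ as a set of unoriented edges. Let $h|_D$ be finitely supported in one of the two closed half-spaces. Then
\[
V_D(h-\theta h)\le2V_D(h)\le V_D(h+\theta h)\;.
\]
\end{lem}

\begin{proof}
We may take $D$ finite. Then $\nu_D$ is the limit as $m\to0$, with all moments, of the law of $\partial\phi$ under the density proportional to $\exp(-\sum_DU(\partial\phi)-m^2\sum\phi^2)$, where $\phi$ lives on the endpoints of $D$. No edge has its endpoints strictly on opposite sides of the hyperplane. So, given $\phi$ on the hyperplane, $(h,\partial\phi)$ and $(\theta h,\partial\phi)$ are independent and have the same law. Their covariance is therefore nonnegative, and their variances are equal.
\end{proof}

\subsection{Enlarging the space of fields}

The next lemma is needed only on the torus.

\begin{lem}\label{lem:entropy}
Let $\G'=\G\oplus\mathcal N$ be an orthogonal sum, and suppose that $q(\gamma+\zeta)=\|\gamma\|^2+q(\zeta)$ for $\gamma\in\G$, $\zeta\in\mathcal N$. Let $\rho$ be the centered Gaussian measure on $\mathcal N$ with precision $q$. Put $\nu=\nu(\G,q,\Lambda)$ and $\nu'=\nu(\G',q,\Lambda)$, and let $\Xi,\Xi'$ be the expectations of $e^{zW(\Lambda)}$ under the centered Gaussians with precision $q$ on $\G,\G'$. Then $\log(\Xi/\Xi')$ and the relative entropy $H(\nu\otimes\rho\,|\,\nu')$ both lie between $0$ and $z\beta\int\|\zeta\|_\Lambda^2\,d\rho$.
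\end{lem}

\begin{proof}
The function $e^{zW}$ is a combination of characters with nonnegative coefficients, and centered Gaussian characteristic functions lie in $[0,1]$. Hence $\Xi'\le\Xi$. Since $\rho$ is even,
\[
H(\nu\otimes\rho\,|\,\nu')+\log\frac{\Xi}{\Xi'}
=2z\sum_{e\in\Lambda}\int\cos(\sqrt\beta\gamma(e))\,d\nu\int\big(1-\cos(\sqrt\beta\zeta(e))\big)\,d\rho\;.
\]
Both terms on the left are nonnegative, and the right side is at most $z\beta\int\|\zeta\|^2_\Lambda\,d\rho$.
\end{proof}

\section{The dielectric constant and the upper bound}\label{sec:upper}

\subsection{Constant fields}

\begin{lem}\label{lem:constant}
For $p\in\R^d$ and every box $B\subset\Z^d$,
\[
V_{K_\ell}(p)=v_\ell\|p\|_{K_\ell}^2\;,\qquad V_{E(B)}(p)\ge v\|p\|^2_{E(B)}\;.
\]
Moreover $(1+2z\beta)^{-1}\le v\le1$, $v$ is nonincreasing in $z$, and $v<1$ if $z>0$.
\end{lem}

\begin{proof}
The set $K_\ell$ consists of the edges inside a cube and of $\ell^{d-1}$ pendant edges in each direction. The variables on the pendant edges are independent of each other and of the rest, and have a common law. The remaining contribution to $V_{K_\ell}(p)$ is invariant under the symmetries of the cube. So $V_{K_\ell}(p)$ is a multiple of $|p|^2$. For the second claim, tile $K_\ell$ by translates of $E(B)$, with $\ell$ a common multiple of the sides of $B$, and use \eqref{eq:cut}.

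The constant field $p$ belongs to $\G_{K_\ell}$. Let $S=\sum_ep(e)U'(\eta(e))$. Integration by parts in the direction $p$ gives
\[
\int(p,\eta)S\,d\nu_{K_\ell}=\|p\|^2\;,\qquad
\int S^2d\nu_{K_\ell}=\sum_ep(e)^2\int U''(\eta(e))\,d\nu_{K_\ell}\le(1+2z\beta)\|p\|^2\;.
\]
The lower bound on $v$ follows by Cauchy--Schwarz. Monotonicity and $v_\ell\le1$ follow from Lemma~\ref{lem:ginibre}. Lastly, write $e^{2z\cos t}=\sum_{j\in\Z}c_je^{ijt}$, where $c_j>0$ if $z>0$. Then $v_1=1-\beta\sum_jj^2c_je^{-\beta j^2/2}\big/\sum_jc_je^{-\beta j^2/2}<1$.
\end{proof}

\subsection{Slowly varying fields}

The translates of $K_\ell$ by $\ell\Z^d$ are called $\ell$-blocks. With sums over $\ell$-blocks, define
\[
\osc_\ell(D,h)=\sum_{K\subset D}\min_{p\in\R^d}\|h-p\|_K^2+\sum_{K\not\subset D}\|h\|^2_{K\cap D}\;.
\]
This is a nonnegative quadratic form in $h$, bounded by $\|h\|_D^2$.

\begin{lem}\label{lem:upper}
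For each $\delta\in(0,1)$ there exist $\ell$, $C$ and $\tau>0$ such that, for all $D$ and all $h$ with $h|_D$ finitely supported,
\[
V_D(h)\le(v+\delta)\|h\|_D^2+C\osc_\ell(D,h)\;.
\]
If $\|h\|_\infty\le\tau$, the same bound holds for $2F_D(h)$.
\end{lem}

\begin{proof}
Choose $\ell$ with $v_\ell\le v+\delta/4$, and cut $D$ along $\ell$-blocks by \eqref{eq:cut}. On incomplete blocks use Lemma~\ref{lem:ginibre}(ii). On a block $K\subset D$, let $p$ be the orthogonal projection of $h$ onto the constants. Then
\[
V_K(h)\le(1+\tfrac\delta4)\,v_\ell\|p\|_K^2+(1+\tfrac4\delta)\|h-p\|_K^2
\le(v+\tfrac\delta2)\|h\|_K^2+C\|h-p\|_K^2\;.
\]
As $K$ has a fixed size, Taylor's formula gives $2F_K(h)\le V_K(h)+\frac\delta2\|h\|_K^2$ when $\|h\|_\infty$ is small enough.
\end{proof}

We introduce the \emph{defect}
\[
\df_D(h)=v\|h\|_D^2-V_D(h)\;.
\]
It is a quadratic form with $|\df_D(h)|\le\|h\|_D^2$, so that
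\begin{equation}\label{eq:cont}
|\df_D(h)-\df_D(g)|\le\|h-g\|_D\,\|h+g\|_D\;.
\end{equation}
By \eqref{eq:cut}, $\df_D\ge\df_{D_1}+\df_{D_2}$ when $D$ is the disjoint union of $D_1$ and $D_2$.

Given numbers $\lambda_n>0$, a sequence $(D_n,h_n)$ is \emph{slow at level $\lambda_n$} if $\|h_n\|^2_{D_n}=O(\lambda_n)$ and $\osc_\ell(D_n,h_n)=o(\lambda_n)$ for every fixed $\ell$. By Lemma~\ref{lem:upper}, a slow sequence satisfies
\begin{equation}\label{eq:defpos}
\liminf_n\lambda_n^{-1}\df_{D_n}(h_n)\ge0\;.
\end{equation}
It is called \emph{saturated} if in addition $\df_{D_n}(h_n)=o(\lambda_n)$. To prove that a slow sequence is saturated, it suffices to bound its defect from above.

\begin{lem}\label{lem:sat}
Fix the level $\lambda_n$.
\begin{enumerate}
\item[(i)] For given $D_n$, the saturated sequences $h_n$ form a vector space. It contains all sequences with $\|h_n\|_{D_n}^2=o(\lambda_n)$.
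\item[(ii)] Let $(D_n,h_n)$ be saturated and $D_n'\subset D_n$. If $h_n$ is slow on $D'_n$ and on $D_n\setminus D_n'$, then $(D'_n,h_n)$ is saturated.
\end{enumerate}
\end{lem}

\begin{proof}
Slow sequences form a vector space. If $g_n,h_n$ are saturated, the parallelogram identity gives $\df(h_n+g_n)+\df(h_n-g_n)=o(\lambda_n)$, and \eqref{eq:defpos} applies to both terms. This proves (i). For (ii), combine $\df_{D_n'}\le\df_{D_n}-\df_{D_n\setminus D_n'}$ with \eqref{eq:defpos}.
\end{proof}

Suppose that $\partial\Omega$ has measure zero and that $h_n\leadsto h$, with each $h_n$ finitely supported. Then $(E_n(\Omega),h_n)$ is slow at level $1$. Indeed, by approximation in $L^2$ we may assume $h_n(x,i)=n^{-d/2}h_i(x/n)$ with $h$ continuous and compactly supported. The first sum in $\osc_\ell$ then tends to zero by uniform continuity. So does the second, because after rescaling it involves only points within $O(\ell/n)$ of $\partial\Omega$. Since $\|h_n\|_\infty\to0$, Lemma~\ref{lem:upper} yields
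\begin{equation}\label{eq:upper}
\limsup_n2F_{E_n(\Omega)}(h_n)\le v\int_\Omega|h|^2\;.
\end{equation}

\section{The reflection steps}\label{sec:lower}

\subsection{Some additional definitions}

For $1\le r\le d$ and a box $B\subset\Z^{d-r}$, define the slab $\Sigma(r,B)=E(\Z^r\times B)$. It is invariant under all lattice symmetries acting on the first $r$ coordinates. A sequence of boxes is \emph{growing} if all its sides tend to infinity. For $r=d$ we understand $\Sigma(d,B)=E$ and $|B|=1$.

Let $\mathcal U_r$ be the space of compactly supported Lipschitz functions on $\R^r$ which are $C^1$ outside a finite union of hyperplanes. For a function $u$ on $\R^r$ and $x\in\Z^d$ put
\[
u^n(x)=n\,u(x_1/n,\dots,x_r/n)\;.
\]
If $u\in\mathcal U_r$, the field $\partial u^n$ is bounded and vanishes in the last $d-r$ directions. After rescaling it converges almost everywhere to $\nabla u$. So for growing $B_n$, the argument preceding \eqref{eq:upper} shows that $(\Sigma(r,B_n),\partial u^n)$ is slow at level $n^r|B_n|$, and
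\begin{equation}\label{eq:norm}
\|\partial u^n\|^2_{\Sigma(r,B_n)}=n^r|B_n|\Big(\int|\nabla u|^2+o(1)\Big)\;.
\end{equation}
Let $\mathcal S_r$ be the set of $u\in\mathcal U_r$ for which this sequence is saturated for \emph{every} growing sequence $B_n$. The goal of this section is the following.

\begin{prop}\label{prop:main}
$\mathcal S_r=\mathcal U_r$ for $r=1,\dots,d$.
\end{prop}

One function is enough for each $r$.

\begin{lem}\label{lem:one}
If $\mathcal S_r$ contains a nonzero function $u$, then $\mathcal S_r=\mathcal U_r$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:sat}, \eqref{eq:cont} and \eqref{eq:norm}, $\mathcal S_r$ is a linear subspace of $\mathcal U_r$, closed for the norm $\|\nabla\cdot\|_{L^2}$. It is invariant under translations. Indeed, for $y\in\R^r$ the field $\partial(u(\cdot-y))^n$ differs from the lattice translate of $\partial u^n$ by $\lfloor ny\rfloor$ by a field of squared norm $o(n^r|B_n|)$, and lattice translations preserve the defect.

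The Fourier transform $\hat u$ is analytic, so $|k|\hat u(k)\ne0$ almost everywhere. By uniqueness of the Fourier transform in $L^1$, no nonzero element of $L^2(\R^r)$ is orthogonal to all the functions $e^{ik\cdot y}|k|\hat u(k)$. Thus the translates of $u$ span a dense subspace of $\mathcal U_r$.
\end{proof}

We will use Lemma~\ref{lem:RP} in terms of defects. If $h$ is as in that lemma and also vanishes on the edges inside the hyperplane, then $h$ and $\theta h$ have disjoint supports, and
\begin{equation}\label{eq:evenodd}
\df_D(h+\theta h)\le2\df_D(h)\le\df_D(h-\theta h)\;.
\end{equation}

\subsection{Functions of one variable}

\begin{lem}\label{lem:base}
$\mathcal S_1=\mathcal U_1$.
\end{lem}

\begin{proof}
Fix a box $B\subset\Z^{d-1}$ and an integer $R\ge1$. Let $\chi_a$ be the indicator of the edges $(x,1)$ with $0\le x_1<a$. Let $D(a)$ consist of the edges of $\Sigma(1,B)$ both of whose endpoints satisfy $-R\le x_1\le a+R$. The reflection $\theta$ in $\{x_1=a\}$ preserves $D(2a)$, and $\chi_{2a}=\chi_a-\theta\chi_a$. By Lemma~\ref{lem:RP} and \eqref{eq:cut},
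\[
V_{D(2a)}(\chi_{2a})\le2V_{D(2a)}(\chi_a)\le2V_{D(a)}(\chi_a)\;.
\]
Now $D(a)\subset D'=E([-R,a+R]\times B)$ and $\|\chi_a-\ee_1\|^2_{D'}=(2R+1)|B|$. Hence, by Lemma~\ref{lem:constant},
\[
V_{D(a)}(\chi_a)^{1/2}\ge V_{D'}(\chi_a)^{1/2}\ge(va|B|)^{1/2}-((2R+1)|B|)^{1/2}\;.
\]
Taking $a=2^jn$ and $j\to\infty$ in these two inequalities, we get $V_{D(n)}(\chi_n)\ge vn|B|$. Letting $R\to\infty$ gives $\df_{\Sigma(1,B)}(\chi_n)\le0$, for all $n$ and $B$.

For growing $B_n$, the sequence $\chi_n$ is slow at level $n|B_n|$, and is therefore saturated. The same holds for its translate by $n\ee_1$. The difference of the two is $\partial u^n$ for $u(y)=(1-|y-1|)_+$. Apply Lemmas~\ref{lem:sat} and~\ref{lem:one}.
\end{proof}

\subsection{Adding a variable}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Assume that $\mathcal S_r=\mathcal U_r$ for some $r<d$. Write the first $r+1$ coordinates as $(x',s,t)$ with $x'\in\R^{r-1}$. Fix a nonzero $g\in C_c^\infty(\R^{r-1})$, or $g=1$ if $r=1$, and put
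\[
\psi=g(x')\sin^2\pi s\;,\qquad\tilde\psi=g(x')\sin^2\pi t\;,
\]
\[
w=\psi-\tilde\psi=g(x')\sin\pi(s+t)\sin\pi(s-t)\;.
\]
The function $w$ is odd about every hyperplane $\{s\pm t=c\}$ with $c\in\Z$. For positive integers $a,b$ define
\[
w_{a,b}=w\cdot1\{0\le s+t\le a,\ 0\le s-t\le b\}\in\mathcal U_{r+1}\;.
\]
By Lemma~\ref{lem:one}, it suffices to prove $w_{1,1}\in\mathcal S_{r+1}$. Fix a growing sequence $B_n\subset\Z^{d-r-1}$ and write $\Sigma_n=\Sigma(r+1,B_n)$.

\medskip\noindent\emph{Step 1: odd reflections.}
Let $D_n(a,b)$ be the set of edges of $\Sigma_n$ both of whose endpoints satisfy
\[
-R_n\le s+t\le na+R_n\;,\qquad-R_n\le s-t\le nb+R_n\;.
\]
It contains the support of $\partial w^n_{a,b}$ in $\Sigma_n$. By the definition of $V_{\Sigma_n}$ as a limit, we can choose the integer $R_n\ge1$ so large that
\[
\df_{\Sigma_n}(\partial w^n_{1,1})\le1+\df_{D_n(1,1)}(\partial w^n_{1,1})\;.
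\]
No bound on $R_n$ is needed. The reflection $\theta$ in $\{s+t=na\}$ preserves $D_n(2a,b)$, and $w^n_{2a,b}=w^n_{a,b}-w^n_{a,b}\circ\theta$. By \eqref{eq:evenodd} and \eqref{eq:cut},
\[
\df_{D_n(2a,b)}(\partial w^n_{2a,b})\ge2\df_{D_n(2a,b)}(\partial w^n_{a,b})\ge2\df_{D_n(a,b)}(\partial w^n_{a,b})\;.
\]
The same holds for doubling $b$. Let $k=k_n$ be a power of $2$ with $k\ge R_n$, and let $D_n=D_n(k,k)$. Iterating,
\begin{equation}\label{eq:step1}
\df_{\Sigma_n}(\partial w^n_{1,1})\le1+k^{-2}\df_{D_n}(\partial w^n_{k,k})\;.
\end{equation}
From now on we work at the level
\[
\lambda_n=k^2n^{r+1}|B_n|\;.
\]

\medskip\noindent\emph{Step 2: even reflections.}
We claim that $(D_n,\partial\psi^n)$ is saturated. The boxes $B_n'=[-2kn,2kn)\times B_n\subset\Z^{d-r}$ are growing; let $\Sigma_n'=\Sigma(r,B_n')$. For $n\ge2$ we have $|s|,|t|\le\frac32kn$ on $D_n$, so $D_n\subset\Sigma_n'$.

The function $u=\psi\cdot1\{0\le s\le1\}$ belongs to $\mathcal U_r$. By the induction hypothesis,
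\[
\df_{\Sigma_n'}(\partial u^n)=o(n^r|B_n'|)=o(\lambda_n/k)\;.
\]
Successive even reflections in $s=n,2n,4n,\dots,kn$, and then in $s=0$, turn $u^n$ into $\bar u^n$, where $\bar u=\psi\cdot1\{|s|\le2k\}$. They all preserve $\Sigma'_n$. So the first inequality in \eqref{eq:evenodd} gives
\[
\df_{\Sigma_n'}(\partial\bar u^n)\le4k\df_{\Sigma_n'}(\partial u^n)=o(\lambda_n)\;.
\]

We check that $\partial\bar u^n$ is slow on each of $\Sigma_n'$, $D_n$ and $\Sigma_n'\setminus D_n$. It is bounded and is supported on $O(\lambda_n)$ edges of $\Sigma_n'$. It varies by $O(\ell/n)$ on each $\ell$-block, since $\nabla\bar u$ is Lipschitz uniformly in $k$. For fixed $\ell$, the blocks which meet its support and are split by $\Sigma_n'$ number $o(\lambda_n)$, because $B_n'$ is growing. Those split by the four diagonal faces of $D_n$ number $O(n^{r-1}\cdot kn\cdot|B_n|)=o(\lambda_n)$.

Thus $(\Sigma_n',\partial\bar u^n)$ is saturated, and by Lemma~\ref{lem:sat}(ii) so is $(D_n,\partial\bar u^n)$. On $D_n$ one has $\partial\bar u^n=\partial\psi^n$, which proves the claim. The same argument with the roles of $s$ and $t$ exchanged shows that $(D_n,\partial\tilde\psi^n)$ is saturated.

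\medskip\noindent\emph{Step 3: conclusion.}
By Lemma~\ref{lem:sat}(i), $(D_n,\partial w^n)$ is saturated. On $D_n$, the bounded fields $\partial w^n$ and $\partial w^n_{k,k}$ differ only in the margin of width $R_n\le k$, hence on
\[
O(n^{r-1}\cdot kn\cdot R_n\,|B_n|)=O(\lambda_n/n)
\]
edges. Therefore $\df_{D_n}(\partial w^n_{k,k})=o(\lambda_n)$, and \eqref{eq:step1} gives $\df_{\Sigma_n}(\partial w_{1,1}^n)\le o(n^{r+1}|B_n|)$. So $w_{1,1}\in\mathcal S_{r+1}$. Together with Lemma~\ref{lem:base}, this completes the induction.
\end{proof}

\section{Proof of the scaling limits}\label{sec:proofs}

\subsection{Infinite volume and free boundary conditions}

Let $\Omega$ be $\R^d$ or a bounded open set with smooth boundary. Let $P_\Omega$ be the orthogonal projection in $L^2(\Omega;\R^d)$ onto the closure of $\{\nabla u|_\Omega:u\in C_c^\infty(\R^d)\}$. By the Helmholtz decomposition \cite[Chapter I, \S1]{Tem77}, its kernel is the closure of the divergence free fields in $C_c^\infty(\Omega;\R^d)$.

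\begin{prop}\label{prop:free}
Let $D_n=E_n(\Omega)$, and let $h_n\leadsto h$ with each $h_n$ finitely supported. Then $V_{D_n}(h_n)$ and $2F_{D_n}(h_n)$ both converge to $v\|P_\Omega h\|^2_{L^2(\Omega)}$.
\end{prop}

\begin{proof}
First consider $g_n=n^{-d/2}\partial u^n+[\sigma]_n$, where $u\in C_c^\infty(\R^d)$ and $\sigma\in C_c^\infty(\Omega;\R^d)$ is divergence free. For large $n$, the field $[\sigma]_n$ is supported in $D_n$ and is divergence free. It is thus orthogonal to $\G_{D_n}$ and can be dropped. By Proposition~\ref{prop:main} with $r=d$, the sequence $(E,n^{-d/2}\partial u^n)$ is saturated at level $1$. By Lemma~\ref{lem:sat}(ii) it is saturated on $D_n$, that is, $V_{D_n}(g_n)\to v\int_\Omega|\nabla u|^2$. The inequality $V\le2F$ and \eqref{eq:upper} show that $2F_{D_n}(g_n)$ has the same limit.

In general, choose $u$ and $\sigma$ so that $\limsup_n\|h_n-g_n\|_{D_n}$ is arbitrarily small. For conjugate exponents $p,p'$, H\"older's inequality and Lemma~\ref{lem:ginibre}(ii) give
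\[
F_{D_n}(h_n)\le\tfrac1pF_{D_n}(pg_n)+\tfrac{p'}2\|h_n-g_n\|_{D_n}^2\;,\qquad
V_{D_n}(h_n)^{1/2}\ge V_{D_n}(g_n)^{1/2}-\|h_n-g_n\|_{D_n}\;.
\]
Let $n\to\infty$, then remove the approximation, and finally let $p\downarrow1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
The second statement is Proposition~\ref{prop:free} for $\Omega=\R^d$, combined with Proposition~\ref{prop:thermo}. The first follows from \eqref{eq:flux}, since $\|Ph\|^2_{L^2}=\int f(-\Delta)^{-1}f$ when $f=-\dv h$.
\end{proof}

\subsection{A container in the torus}

\begin{proof}[Proof of Theorem~\ref{thm:container}]
Write $\Lambda_n=E_n(\Omega)$ and $\G=\G_n^{\rm per}$. The Dirichlet and Thomson principles state that
\begin{equation}\label{eq:var}
\int_\T f(-\dv\epsilon_\Omega\nabla)^{-1}f
=\sup_u\int_\T\big(2fu-\epsilon_\Omega|\nabla u|^2\big)
=\inf_{-\dv h=f}\int_\T\epsilon_\Omega^{-1}|h|^2\;,
\end{equation}
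where by density $u$ and $h$ may be taken smooth. Fix a smooth $h$ with $-\dv h=f$ and let $h_n=[h]_n$.

\medskip\noindent\emph{Upper bound.}
Since $\G\subset\G_{\Lambda_n}\oplus\R^{K_n\setminus\Lambda_n}$, Lemma~\ref{lem:ginibre} gives
\[
2\log Z_n^\Omega(f)\le2F_{\Lambda_n}(h_n)+\|h_n\|^2_{K_n\setminus\Lambda_n}\;.
\]
By \eqref{eq:upper}, the upper limit of the right side is at most $\int\epsilon_\Omega^{-1}|h|^2$. Take the infimum over $h$.

\medskip\noindent\emph{Lower bound.}
It suffices to bound from below the variance $V_n$ of $X=(h_n,\eta)$ under $\nu=\nu(\G,\|\cdot\|^2,\Lambda_n)$. Choose an open set $\Omega'$ with smooth boundary such that $\overline\Omega\subset\Omega'$ and $\overline{\Omega'}\subset(0,1)^d$. Set
\[
D_n=E_n(\Omega')\;,\qquad\G'=\G_{D_n}\oplus\R^{K_n\setminus D_n}\;,\qquad\mathcal N=\G'\cap\G^\perp\;.
\]
Fix an integer $J\ge1$ and take $n>2J$. Let $\Pi$ be the orthogonal projection onto the divergence free fields on $\T_n$ which contain only the frequencies $e^{2\pi ik\cdot x/n}$ with $|k|_\infty\le J$. Put
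\[
q(\eta)=\|\eta\|^2+J^2\|\Pi\eta\|^2\;.
\]
Since $\Pi$ vanishes on $\G$, we are in the setting of Lemma~\ref{lem:entropy}. Lemma~\ref{lem:harmonic} in the appendix shows that for large $n$
\begin{equation}\label{eq:small}
\int\|\zeta\|^2_{\Lambda_n}\,d\rho\le C/J\;,\qquad\int(h_n,\zeta)^2\,d\rho\le C/J^2\;.
\end{equation}
Here and below $C$ does not depend on $n$ or $J$. By Lemma~\ref{lem:entropy} and Pinsker's inequality, the total variation distance between $\nu\otimes\rho$ and $\nu'=\nu(\G',q,\Lambda_n)$ is at most $CJ^{-1/2}$. By Lemma~\ref{lem:ginibre}(ii), $X$ has a bounded fourth moment under both measures. Its two variances therefore differ by at most $CJ^{-1/4}$. Its variance under $\nu\otimes\rho$ is $V_n+O(J^{-2})$, by \eqref{eq:small}. Its variance under $\nu'$ can only decrease if we add dipoles on $D_n\setminus\Lambda_n$. Hence
\begin{equation}\label{eq:compare}
V_n\ge V_n''-CJ^{-1/4}\;,
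\end{equation}
where $V_n''$ is the variance of $X$ under $\nu''=\nu(\G',q,D_n)$.

The measure $\nu''$ is obtained by inserting the weight $\exp(-\frac12J^2\|\Pi\eta\|^2)$ into the product of $\nu_{D_n}$ and a standard Gaussian on $\R^{K_n\setminus D_n}$. The range of $\Pi$ has a real orthonormal basis $\sigma_{n,1},\dots,\sigma_{n,M}$, with $M$ independent of $n$, such that $\sigma_{n,j}\leadsto\sigma_j$ for smooth divergence free fields $\sigma_j$ on $\T$. Indeed, at frequency $k\ne0$ the admissible amplitudes are those orthogonal to $n(e^{2\pi ik_j/n}-1)_{j\le d}$, which converges to $2\pi ik$; at frequency $0$ all amplitudes are admissible.

By Proposition~\ref{prop:free}, under the product measure the variables $X$ and $(\sigma_{n,j},\eta)$ converge jointly, in law and with all moments, to a centered Gaussian vector. The limiting variance associated with a vector field $g$ is
\[
v\|P_{\Omega'}g\|^2_{L^2(\Omega')}+\int_{\T\setminus\Omega'}|g|^2=\sup_{\xi\in\mathcal H}\int_\T\big(2g\cdot\xi-\epsilon_{\Omega'}|\xi|^2\big)\;,
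\]
where $\mathcal H$ consists of the $\xi\in L^2(\T;\R^d)$ whose restriction to $\Omega'$ is in the range of $P_{\Omega'}$. The weight is a bounded continuous positive function of these variables, and inserting it into a Gaussian measure adds to the precision. Thus
\[
\lim_nV_n''=\sup_{\xi\in\mathcal H}\Big\{\int_\T\big(2h\cdot\xi-\epsilon_{\Omega'}|\xi|^2\big)-J^2\sum_{j=1}^M\Big(\int_\T\sigma_j\cdot\xi\Big)^2\Big\}\;.
\]
Take $\xi=\nabla u$ with $u\in C^\infty(\T)$, for which the last sum vanishes. Letting $J\to\infty$ in \eqref{eq:compare}, we obtain
\[
\liminf_nV_n\ge\int_\T\big(2fu-\epsilon_{\Omega'}|\nabla u|^2\big)\;.
\]
Since $\partial\Omega$ has measure zero, $|\Omega'\setminus\Omega|$ can be made arbitrarily small. Taking then the supremum over $u$, and recalling $V_n\le2\log Z_n^\Omega(f)$, we conclude that $V_n$ and $2\log Z_n^\Omega(f)$ both converge to \eqref{eq:var}.
\end{proof}

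\subsection{The filled torus}

\begin{proof}[Proof of Theorem~\ref{thm:filled}]
Let $F_n^{\rm per}$ and $V_n^{\rm per}$ refer to the filled torus. As $\G_n^{\rm per}\subset\G_{K_n}$, we have $F_n^{\rm per}\le F_{K_n}$ and $V_n^{\rm per}\le V_{K_n}$.

(a) Apply \eqref{eq:upper} with $\Omega=[0,1)^d$ and $h=\nabla(-\Delta)^{-1}f$.

(b) With the same $h$, the field $sn^{d/2}[h]_n$ is bounded by $|s|\,\|h\|_\infty$ and is slow on $K_n$ at level $n^d$. So Lemma~\ref{lem:upper} gives the upper bound as $s\to0$. For the lower bound take $\Omega=(\delta,1-\delta)^d$. Removing the dipoles outside $E_n(\Omega)$ changes $zW$ by at most $Cz\delta n^d$. With $V_n$ as in the previous proof, Lemma~\ref{lem:ginibre}(ii) gives
\[
\log Z_n(sn^{d/2}f)\ge\tfrac12s^2n^dV_n-Cz\delta n^d\;.
\]
Divide by $s^2n^d$, and let $n\to\infty$ and then $\delta\to0$. By \eqref{eq:var}, the lower limit is at least $Q(f)$ for every $s\ne0$.

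(c) Let $T_n(\beta)$ be the trace of the nonnegative quadratic form $A=V_{K_n}-V_n^{\rm per}$ on $\R^{K_n}$. We apply Lemma~\ref{lem:entropy} with $\G=\G_n^{\rm per}$, $\G'=\G_{K_n}$, $\Lambda=K_n$ and $q=\|\cdot\|^2$. Here $\dim\mathcal N=dn^{d-1}$, so $\Psi_n(\beta)=\log(\Xi/\Xi')$ satisfies
\[
0\le\Psi_n(\beta)\le z\beta\,dn^{d-1}\;.
\]
Changing variables to $\sqrt\beta\,\eta$ before differentiating shows that $2\beta\,\partial_\beta\log\Xi=\int\|\eta\|^2d\nu-\dim\G$, and likewise for $\Xi'$. Hence $T_n=dn^{d-1}-2\beta\Psi_n'$, and for $0<\beta_1<\beta_2$,
\[
\int_{\beta_1}^{\beta_2}T_n(\beta)\,\frac{d\beta}{\beta}\le Cn^{d-1}\;.
\]
It follows that $\sum_NN^{-2}L^{-N(d-1)}T_{L^N}(\beta)<\infty$ for almost every $\beta$. Fix such a $\beta$, so that $T_n=O(N^2n^{d-1})$ along $n=L^N$.

Write $f=-\dv h$ with $h\in C_c^\infty(\R^d;\R^d)$, and let $h_m=[h]_m$. Then $\|h_m\|_{\ell^1}^2=O(m^d)$. For large $N$, at least $n^d/2$ lattice translates $\tau h_m$ are supported in $K_n$. By Cauchy--Schwarz,
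\[
A(\tau h_m)\le\|h_m\|_{\ell^1}\sum_e|h_m(e)|\,A(1_{\tau e})\;,
\]
and the sum of the right side over these translates is at most $\|h_m\|^2_{\ell^1}T_n$. So one of them has $A(\tau h_m)=O(N^2m^d/n)=o(1)$. By translation invariance on the torus and on $\Z^d$,
\[
2F^{\rm per}_n(h_m)\ge V_n^{\rm per}(\tau h_m)\ge V_{K_n}(\tau h_m)-o(1)\ge V_E(h_m)-o(1)\;.
\]
The right side tends to $v\|Ph\|^2_{L^2}$, by Proposition~\ref{prop:free}.

Conversely, let $\Omega$ be a ball containing the support of $h$. For large $N$ we can cut $E_m(\Omega)$ out of the torus, which gives $2F_n^{\rm per}(h_m)\le2F_{E_m(\Omega)}(h_m)\to v\|P_\Omega h\|^2$. Here $\|P_\Omega h\|$ is the distance from $h$ to the divergence free fields in $C_c^\infty(\Omega;\R^d)$. It decreases to $\|Ph\|$ as $\Omega\uparrow\R^d$.
\end{proof}

\begin{rem}
What remains open for the filled torus is the inequality $\liminf_nV_n^{\rm per}([h]_n)\ge2Q(f)$, where $f=-\dv h$. With Theorem~\ref{thm:filled}(a) it would give $Z_n(f)\to e^{Q(f)}$. Filling the corridor can only decrease the variance, so Theorem~\ref{thm:container} does not imply it. Other non-convex gradient models have coexisting phases of different stiffness \cite{BK07}, and we have not excluded that filling the corridor selects a stiffer phase.
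\end{rem}

\appendix
\section{Estimates on harmonic fields}

We use the standard interior estimate for discrete harmonic functions. If $R$ is large and $\psi$ is harmonic on $\{y\in\Z^d:|y-x|<R\}$, then
\begin{equation}\label{eq:interior}
\psi(x)^2+R^2\sum_i\partial\psi(x,i)^2\le C_d\,R^{-d}\sum_{|y-x|<R}\psi(y)^2\;.
\end{equation}
This is the mean value inequality combined with the difference estimate; see \cite[Section~6.3]{LL10} or \cite[Section~3.3]{She13}.

\begin{lem}\label{lem:harmonic}
In the setting of the proof of Theorem~\ref{thm:container}, the bounds \eqref{eq:small} hold for large $n$, with $C$ depending only on $d$, $\Omega$, $\Omega'$ and $h$.
\end{lem}

\begin{proof}
For a field $g$ on $\T_n$ put $\|\nabla g\|^2=\sum_{x,i,j}(g(x+\ee_j,i)-g(x,i))^2$. By Plancherel's formula, the part of $g$ with frequencies $|k|_\infty>J$ has norm at most $nJ^{-1}\|\nabla g\|$. A field $\zeta\in\mathcal N$ is divergence free, so its part with frequencies $|k|_\infty\le J$ is $\Pi\zeta$, whose norm is at most $J^{-1}q(\zeta)^{1/2}$. Consequently
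\begin{equation}\label{eq:weak}
|(g,\zeta)|\le J^{-1}\big(\|g\|+n\|\nabla g\|\big)\,q(\zeta)^{1/2}\;.
\end{equation}
The variance of a linear form $Y$ under $\rho$ is $\sup_{\zeta\in\mathcal N\setminus\{0\}}Y(\zeta)^2/q(\zeta)$. Since $\|h_n\|+n\|\nabla h_n\|\le C$, the second bound in \eqref{eq:small} follows.

A field $\zeta\in\mathcal N$ is also a gradient on $D_n$. Hence each component $\zeta(\cdot,i)$ is harmonic at the points of $n\Omega'$ at distance more than $3$ from its complement. Choose $\chi\in C_c^\infty(\Omega')$ with $0\le\chi\le1$ and $\chi=1$ near $\overline\Omega$, and let $g(x,i)=\chi(x/n)\zeta(x,i)$. Applying \eqref{eq:interior} with $R$ a small multiple of $n$, we get
\[
\|g\|+n\|\nabla g\|\le C\|\zeta\|\;,\qquad\max_{e\in\Lambda_n}\zeta(e)^2\le Cn^{-d}(g,\zeta)\;.
\]
By \eqref{eq:weak}, $\zeta(e)^2\le Cn^{-d}J^{-1}q(\zeta)$ for all $e\in\Lambda_n$ and $\zeta\in\mathcal N$. Thus $\zeta(e)$ has variance at most $Cn^{-d}J^{-1}$ under $\rho$. Summation over $e\in\Lambda_n$ gives the first bound in \eqref{eq:small}.
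\end{proof}

\begin{thebibliography}{OAI26b}

\bibitem[AK23]{AK23}
S.~Adams and A.~Koller. Characterising the infinite volume scaling limit of gradient models with non-convex energy. arXiv:2306.12226, 2023.

\bibitem[AKM19]{AKM19}
S.~Armstrong, T.~Kuusi, and J.-C. Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.

\bibitem[BCS26]{BCS26}
S.~Buchholz, C.~Cotar, and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field. arXiv:2608.14526, 2026.

\bibitem[BK07]{BK07}
M.~Biskup and R.~Koteck\'y. Phase coexistence of gradient Gibbs states. \emph{Probab. Theory Related Fields}, 139:1--39, 2007.

\bibitem[BS11]{BS11}
M.~Biskup and H.~Spohn. Scaling limit for a class of gradient fields with nonconvex potentials. \emph{Ann. Probab.}, 39:224--251, 2011.

\bibitem[BY90]{BY90}
D.~Brydges and H.-T. Yau. Grad $\phi$ perturbations of massless Gaussian fields. \emph{Comm. Math. Phys.}, 129:351--392, 1990.

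\bibitem[CD12]{CD12}
C.~Cotar and J.-D. Deuschel. Decay of covariances, uniqueness of ergodic component and scaling limit for a class of $\nabla\phi$ systems with non-convex potential. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 48:819--853, 2012.

\bibitem[Dim09]{Dim09}
J.~Dimock. Infinite volume limit for the dipole gas. \emph{J. Stat. Phys.}, 135:393--427, 2009.

\bibitem[FILS78]{FILS78}
J.~Fr\"ohlich, R.~Israel, E.~H. Lieb, and B.~Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.}, 62:1--34, 1978.

\bibitem[FP78]{FP78}
J.~Fr\"ohlich and Y.~M. Park. Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems. \emph{Comm. Math. Phys.}, 59:235--266, 1978.

\bibitem[FS81]{FS81}
J.~Fr\"ohlich and T.~Spencer. On the statistical mechanics of classical Coulomb and dipole gases. \emph{J. Statist. Phys.}, 24:617--701, 1981.

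\bibitem[Gin70]{Gin70}
J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.}, 16:310--328, 1970.

\bibitem[GK83]{GK83}
K.~Gaw\c{e}dzki and A.~Kupiainen. Block spin renormalization group for dipole gas and $(\nabla\varphi)^4$. \emph{Ann. Physics}, 147:198--243, 1983.

\bibitem[Hil16]{Hil16}
S.~Hilger. Scaling limit and convergence of smoothed covariance for gradient models with non-convex potential. arXiv:1603.04703, 2016.

\bibitem[LL10]{LL10}
G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem[NS97]{NS97}
A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.}, 183:55--84, 1997.

\bibitem[OAI26a]{OAI26a}
OpenAI. BKT universality for height and planar spin fields. Preprint, \texttt{github.com/openai/math}, September 2026.

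\bibitem[OAI26b]{OAI26b}
OpenAI. The critical correlation exponent of the planar XY model. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[RS17]{RS17}
O.~Regev and N.~Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.}, 31:749--757, 2017.

\bibitem[She13]{She13}
H.~Shen. A renormalization group method by harmonic extensions and the classical dipole gas. arXiv preprint, November 2013.

\bibitem[Tem77]{Tem77}
R.~Temam. \emph{Navier--Stokes Equations: Theory and Numerical Analysis}. North-Holland, 1977.

\end{thebibliography}
\end{document}
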